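\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

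\title[Soliton resolution near the logarithmic limit]
{Soliton resolution for generalized Korteweg--de Vries equations near the logarithmic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the generalized Korteweg--de Vries equation
\[
\partial_tu+\partial_x\left(\partial_x^2u+|u|^p\right)=0
\]
with arbitrary data in $H^1(\R)$. We show that there is an absolute constant $p_0>1$ such that, for $1<p<p_0$, every solution satisfying the local energy inequality converges to a sum of decoupled solitons in $H^1(x>\beta t)$ as $t\to\infty$, where $\beta>0$ may be arbitrarily small. Such solutions exist for all data, and no assumption is made on their size, sign or decay. Data of negative energy produce at least one soliton. The proof rests on a monotonicity formula for large solutions, which comes from an exact identity for the logarithmic equation obtained as $p\to1$.
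\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long-time behaviour of real solutions of the generalized Korteweg--de Vries equation
\begin{equation}\label{P}\tag{$P$}
\partial_tu+\partial_x\left(\partial_x^2u+|u|^p\right)=0,\qquad u(0)=u_0\in H^1(\R),
\end{equation}
where $1<p<5$. Equations of this type model long waves in nonlinear dispersive media. The case $p=2$ is the KdV equation. The flow formally preserves the mass and the energy
\[
M(u)=\int_\R u^2\,dx,\qquad E(u)=\int_\R\Big(\frac12u_x^2-\frac{|u|^pu}{p+1}\Big)dx.
\]
For each $c>0$ there is a soliton $Q_c(x-ct)$, and
\begin{equation}\label{sol}
Q_c(x)^{p-1}=\frac{(p+1)c}{2}\sech^2\frac{(p-1)\sqrt c\,x}{2},\qquad
2E(Q_c)=-\lambda cM(Q_c),\qquad \lambda:=\frac{5-p}{p+3}.
\end{equation}

The {\sl soliton resolution conjecture} predicts that a solution separates into solitons, which travel to the right, and a remainder which they leave behind. It originates in the computations of Zabusky and Kruskal \cite{ZK}; see the survey \cite{TaoBull}. For the KdV equation with decaying data it was proved by Eckhaus and Schuur \cite{ES}, and Chen and Liu \cite{CL} treated the modified KdV equation, where breathers also appear. Both proofs use inverse scattering. Without integrability, large-data resolution is known for some other models, such as the radial energy-critical wave equation \cite{DKM,JL}.

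For subcritical KdV equations that are not integrable, the theory has been perturbative. Pego and Weinstein \cite{PW} and Martel and Merle \cite{MM01,MM08} proved the asymptotic stability of one soliton. Martel, Merle and Tsai \cite{MMT} did the same for well-separated solitons with distinct speeds, and the collision of a large and a small soliton is described in \cite{MM11}. Mu\~noz and Ponce \cite{MP} obtained local decay and excluded standing breathers for a class of nonlinearities. To our knowledge, the emergence of solitons from arbitrary data has not been proved for any non-integrable power.

Our starting point is the relation between powers and the logarithm,
\[
\frac{s^p-s}{p-1}\to s\log s\qquad\text{as }p\to1^+,\quad s>0.
\]
Wang and Zhang \cite{WZ} used it for scalar field equations. Guan and Wei \cite{GW} recently used it to construct ground states of pseudo-relativistic logarithmic equations. They then proved uniqueness for large speed of light by normalizing a difference of solutions. In their argument the divided difference of the logarithm has a good sign in the tails, and the core is controlled by the nondegeneracy of the Gausson. We use these ideas in the opposite direction, passing from the logarithm to the power, and for a dynamical problem.

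After rescaling, positive solutions of \eqref{P} formally tend to solutions of
\begin{equation}\label{Plog}\tag{$P_{\log}$}
\partial_tv+\partial_x\left(\partial_x^2v+v\log v\right)=0.
\end{equation}
This equation was derived by James and Pelinovsky \cite{JP} and studied in \cite{CP}. Its stationary soliton is the Gausson
\[
\g(x)=e^{\frac12-\frac{x^2}{4}}.
\]
We find that \eqref{Plog} has a conserved density whose flux is a sum of squares, up to a derivative, and that enough of this structure survives for $p$ near $1$.

We work with {\sl admissible solutions}, that is, global weak solutions satisfying the local energy inequality (Definition \ref{adm}). One exists for every $u_0\in H^1(\R)$, and every solution in $C([0,\infty);H^3)$ is admissible. Uniqueness is neither claimed nor needed.

\begin{theorem}[\textbf{Soliton resolution}]\label{T1}
There is $p_0\in(1,2)$ with the following property. Let $1<p<p_0$ and let $u$ be an admissible solution of \eqref{P}. Then there is a nonincreasing sequence of speeds $c_j>0$, which is empty, finite, or infinite with limit $0$, such that for every $\beta>0$ different from all $c_j$,
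\[
\lim_{t\to\infty}\Big\|u(t)-\sum_{c_j>\beta}Q_{c_j}(\cdot-x_j(t))\Big\|_{H^1(x>\beta t)}=0
\]
for some functions $x_j$ with $x_j(t)/t\to c_j$ and $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$.
\end{theorem}

\begin{remark}
The number $p_0$ does not depend on the data, and the speeds may coincide. The region $x>\beta t$ is the one used in the perturbative results \cite{MM08,MMT}. The theorem has two limitations. It says nothing about the part of the solution whose asymptotic speed is at most zero. Moreover, $p_0$ comes from a compactness argument and is not explicit, so the quartic equation, for example, remains open.
\end{remark}

The next result guarantees that solitons do appear.

\begin{theorem}[\textbf{Emergence of solitons}]\label{T2}
In Theorem \ref{T1},
\[
\sum_jM(Q_{c_j})\le M(u_0),\qquad \sum_jE(Q_{c_j})\le E(u_0).
\]
In particular, if $E(u_0)<0$, there is at least one soliton, and $c_1\ge 2|E(u_0)|/(\lambda M(u_0))$.
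\end{theorem}

Both theorems follow from a monotonicity formula (Proposition \ref{mono}), which also gives the following estimate.

\begin{theorem}[\textbf{Space-time estimate}]\label{T3}
Let $1<p<p_0$, let $u$ be an admissible solution of \eqref{P}, and let $\sigma>0$. Then
\[
\sup_{y\in\R}\int_0^\infty\!\!\int_\R e^{-|x-\sigma t-y|}\,\big|u_{xx}+|u|^p-\sigma u\big|^2\,dx\,dt<\infty .
\]
\end{theorem}

\begin{remark}
It follows that there are no breathers moving to the right. Indeed, if $u(t+T,x+X)=u(t,x)$ with $T,X>0$, the integrand must vanish for $\sigma=X/T$. Hence $u$ is zero or a soliton.
\end{remark}

The proof follows the flux of $2E+\lambda\sigma M$ through a line of speed $\sigma$. Tao \cite{Tao} compared the fluxes of energy and mass for defocusing equations, and Martel and Merle use such fluxes where the solution is small. Here the line must be allowed to cross large waves. Three difficulties arise. First, the sum of squares holds only for positive functions. Its multiplier $v_x^3/v$, familiar from \cite{BE,Ber}, is singular at zeros, and we continue it across them using the evenness of $|u|^p$. Second, for $p>1$ the flux contains a term that is linear in the distance to a soliton. We remove it by subtracting the first-order Taylor polynomial of the functional at each soliton. Third, the resulting errors must be smaller than the interaction of two solitons, however far apart they are. This is where we use the normalization argument of \cite{GW}. The final integration over $\sigma$ is modelled on propagation estimates in scattering theory \cite{Graf}.

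Section 2 introduces admissible solutions and the logarithmic scaling. Section 3 proves the coercivity of the flux, and Section 4 the monotonicity formula and Theorem \ref{T3}. Theorems \ref{T1} and \ref{T2} are proved in Section 5.

\subsection*{Notation}
\begin{itemize}
\item $\ep=p-1$, $\gamma=2/(4+\ep)$, $\kappa=\ep^3$ and $L=1/\kappa$. Thus $1-\lambda=\ep\gamma$. We always assume that $\ep$ is small.
\item $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\R)$, and $s^\pm=\max\{\pm s,0\}$.
\item $C$ is a positive constant which may change from line to line. In Sections 2.2, 3 and 4.1 it is absolute, and in particular independent of $\ep$. Elsewhere it may depend on $p$ and on the solution.
\end{itemize}

\section{Preliminaries}

\subsection{Admissible solutions}
For $\sigma\in\R$ put
\[
\mathsf e=u_x^2-\frac{2|u|^pu}{p+1},\qquad R_\sigma=u_{xx}+|u|^p-\sigma u,\qquad
P_\sigma=u_x^2+\frac{2|u|^pu}{p+1}-\sigma u^2 .
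\]
Note that $\partial_xP_\sigma=2u_xR_\sigma$. As in \cite{MMT}, we use the weights
\begin{equation}\label{wt}
\varphi(t,x)=\frac2\pi\arctan e^{\nu(x-\sigma t-y)},\qquad \nu>0,\quad \sigma,y\in\R .
\end{equation}
If $u\in C([0,\infty);H^3)$ solves \eqref{P}, and $\chi$ is smooth and bounded with its derivatives, then
\begin{align}
\frac{d}{dt}\int\chi u^2&=\int\chi_tu^2+\chi_x(2uR_0-P_0),\label{mass}\\
\frac{d}{dt}\int\varphi\,\mathsf e&=-\int\sigma\varphi_x\mathsf e+R_0\big(\varphi_xR_0+2(\varphi_xu_x)_x\big).\label{energy}
\end{align}
Here and below an integral sign applies to the whole sum that follows it, up to the next integral sign.

\begin{definition}\label{adm}
An admissible solution is a bounded, weakly continuous map $u:[0,\infty)\to H^1(\R)$ which solves \eqref{P} in distributions, satisfies $E(u(t))\le E(u_0)$, and has the following property. For every weight \eqref{wt}, the function $\varphi_xu_{xx}^2$ is integrable on $(0,T)\times\R$ for all $T$, and \eqref{energy} holds in distributions with $\le$ in place of $=$.
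\end{definition}

Such a solution satisfies \eqref{mass}. For compactly supported $\chi$ this holds because $u_t\in L^2_{loc}H^{-1}_{loc}$. The general case follows by truncation, since after an integration by parts the right side involves only $u$ and $u_x$. In particular the mass is conserved. Adding $\lambda\sigma$ times \eqref{mass} to \eqref{energy} gives
\begin{equation}\label{flux}
\frac{d}{dt}\int\varphi(\mathsf e+\lambda\sigma u^2)\le
-\int\Big[R_\sigma\big(\varphi_xR_\sigma+2(\varphi_xu_x)_x\big)+(1-\lambda)\sigma\varphi_x(2uR_\sigma-P_\sigma)\Big].
\end{equation}

\begin{lemma}\label{exist}
Let $1<p<2$. Every $u_0\in H^1(\R)$ has an admissible solution. For every admissible solution there is $\sigma_*$ such that $\|u(t)\|_{H^1(x>\sigma_*t)}\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Since $u$ is bounded, $\mathsf e+C_0u^2\ge u_x^2+u^2$ for some $C_0$. For $\nu=1$ and $\sigma$ large, \eqref{mass} and \eqref{energy} give
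\begin{equation}\label{kato}
\frac{d}{dt}\int\varphi(\mathsf e+C_0u^2)\le\int\varphi_x\big((C-\sigma)(u_x^2+u^2)-u_{xx}^2\big)\le-\int\varphi_xu_{xx}^2 .
\end{equation}
Taking $y$ large proves the second assertion with $\sigma_*=\sigma+1$, first outside a null set of times and then for all times by weak continuity.

For existence we follow Kato \cite{Kato}. Replace $|s|^p$ by $(s^2+n^{-2})^{p/2}-n^{-p}$, and $u_0$ by $H^\infty$ data converging to it in $H^1$. For a smooth nonlinearity $f$ with $f'(s)=o(s^4)$ at infinity, $H^\infty$ data have global $H^\infty$ solutions \cite{Kato}. The conservation laws and the Gagliardo--Nirenberg inequality bound these solutions $u_n$ in $L^\infty H^1$, so \eqref{kato} holds uniformly in $n$ and $y$.

On a bounded time interval, \eqref{kato} bounds $\partial_x^2u_n$ in $L^2_tL^2(y,y+1)$, and it makes $\|u_n(t)\|_{H^1(x>y)}$ uniformly small for large $y$. By the Aubin--Lions lemma, a subsequence converges locally uniformly and in $L^2_{loc}H^1_{loc}$. Every term of \eqref{energy} then converges, except $-3\int\varphi_x(\partial_x^2u_n)^2$, which is upper semicontinuous. The limit conserves mass, so $u_n(t)\to u(t)$ in $L^2$. This gives $E(u(t))\le E(u_0)$.
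\end{proof}

\subsection{Logarithmic scaling}
Fix $\sigma>0$ and write
\begin{equation}\label{scale}
u(t,x)=\sigma^{1/\ep}\,v\big((\ep\sigma)^{3/2}t,\ (\ep\sigma)^{1/2}(x-\sigma t)\big).
\end{equation}
We call the new variables $t,x$ again. Then $v_t=-R'$, where
\[
R=v''+g(v),\qquad P=v'^2+2G(v),\qquad g(s)=\frac{|s|^p-s}{\ep},\qquad G(s)=\int_0^sg .
\]
The function $g$ is convex and $C^1$. For $s>0$ we have
\[
g(s)=s\ell(s),\qquad g'(s)=1+p\ell(s),\qquad 2G(s)=s^2(\ell(s)-\alpha(s)),
\]
where $\ell(s)=(s^\ep-1)/\ep$ and $\alpha(s)=s^\ep/(2+\ep)$. The soliton $Q_\sigma$ becomes the function $q$ given by
\[
q^\ep=\Big(1+\frac\ep2\Big)\sech^2\frac{\sqrt\ep\,x}{2},\qquad
\mu:=-\frac{q'}{q}=\frac1{\sqrt\ep}\tanh\frac{\sqrt\ep\,x}{2}.
\]
It satisfies $R=P=0$, and $q\to\g$ smoothly on compact sets as $\ep\to0$. On $[0,\infty)$ the function $\mu$ is increasing and concave, and
\begin{gather}
\mu\le\min\{x/2,\ep^{-1/2}\},\qquad xq^{\ep/2}\le C\mu,\qquad \ell(q)=\mu'-\mu^2,\qquad 0<\mu'\le\tfrac12,\label{mu}\\
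e^{-x^2/4}\le q(x)\le Ce^{-20x},\qquad q(\theta x)\le q(x)^\theta\quad(\theta\ge1).\label{q}
\end{gather}
The last inequality holds because $\log q$ is concave and $q(0)>1$. We write $q_a=q(\cdot-a)$.

A {\sl slow weight} is a bounded smooth function $\phi>0$ with $|\phi'|+|\phi''|\le\kappa\phi$. Fix one, let $\varphi$ be a primitive of it, and put
\[
H(v)=\int\varphi\big(v'^2-2G(v)-\gamma v^2\big),\qquad
\cL=R^2+2v''R+\gamma(2vR-P),\qquad \cL_\phi=\phi\cL+2\phi'v'R .
\]
In these terms \eqref{flux} reads $\frac{d}{dt}H(v)\le-\int\cL_\phi$. The gradient of $H$ at $q_a$, computed with $\varphi-\varphi(a)$ in place of $\varphi$, is
\[
Z_a=-2\phi q_a'-2\gamma(\varphi-\varphi(a))q_a=2q_a\big[\phi\,\mu(\cdot-a)-\gamma(\varphi-\varphi(a))\big].
\]
It vanishes when $\ep=0$ and $\phi$ is constant, because $\g'=-x\g/2$. In general, $\mu-\gamma x$ and its first two derivatives are $O(\ep(1+|x|)^3)$. Hence
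\begin{equation}\label{Z}
|Z_a|+|Z_a'|+|\partial_aZ_a|+|\partial_aZ_a'|\le C\ep\,\phi(a)\,q_a^{3/4}e^{-2|x-a|}.
\end{equation}
The function $q'^2-2G(q)-\gamma q^2$ is even, and it has integral zero by \eqref{sol}. Therefore
\begin{equation}\label{Hq}
|H(q_a)|\le C\kappa\phi(a),\qquad \frac{d}{da}H(q_a)=-\langle Z_a,q_a'\rangle .
\end{equation}

\section{Coercivity of the flux}

In this section $v$ depends on $x$ only. We bound $\int\cL_\phi$ from below between two consecutive crests of $v$. Put
\[
\cN=v''^2+g(v)^2+v^2 .
\]

\subsection{A sum of squares}
Where $v>0$, set $r=R/v$ and $\eta=-(\log v)''-\alpha(v)$. Then $P=v^2(r+\eta)$, $P'=2v'R$ and $v''/v=(v'/v)^2-\eta-\alpha(v)$. These relations give the identity on which the paper rests:
\begin{equation}\label{key}
\cL=\Big(\frac{v'P}{v}\Big)'+v^2\Big[r^2-r\eta+\eta^2+(\gamma-\alpha(v))(r-\eta)\Big].
\end{equation}
For the logarithm $\gamma=\alpha=\frac12$, and the last term is absent.

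To use \eqref{key} for functions that change sign, we divide the phase plane into three regions. Where $(v,v')\ne(0,0)$, define $\Omega$ and $Y$ by
\[
Y^2=\frac{5(1+\Omega^\ep)}{4\ep},\qquad \Omega=\max\{|v|,|v'|/Y\}.
\]
They are uniquely determined and locally Lipschitz in $(v,v')$, since $\Omega\mapsto\Omega Y$ has derivative at least $Y$. Put $v_1=|v'|/Y$ and $v_2=v''/Y^2$. The regions are
\[
\text{(I)}\ \ v_1\le v,\qquad \text{(II)}\ \ 0\le v<v_1,\qquad \text{(III)}\ \ v<0 .
\]
Let $\cR=v^2(r^2+\eta^2)$ in (I), let $\cR=Y^4(v_2^2+\Omega^2)$ in (II) and (III), and let $\cR=0$ where $v=v'=0$.

\begin{lemma}\label{calib}
Let $I$ be a closed interval, and let $v\in H^2(I)$ with $v'=0$ at the finite endpoints. Then
\begin{gather}
\int_I\cL_\phi\ge C^{-1}\int_I\phi\cR-C\ep\int_I\phi\cN,\label{A}\\
\int_I\phi\cN\le C\int_I\phi(\cR+v^2).\label{G}
\end{gather}
\end{lemma}

\begin{proof}
Integration by parts gives
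\begin{equation}\label{interp}
\int_I\phi v'^2\le\int_I\phi(2|vv''|+v^2).
\end{equation}
Let $l=\ell(\Omega)/Y^2\in[-\frac45,\frac45]$, $z=v_1-v$ and $\theta=l^-+\theta_0$, where $\theta_0>0$ is a small absolute constant. Define
\[
\Theta=\sgn(v')Y^3\vartheta-\alpha(\Omega)vv',\qquad
\vartheta=\begin{cases}
v_1^3/v+lvv_1&\text{in (I)},\\
(1+l)v^2+(3-\theta)vz+3z^2&\text{in (II)},\\
3v_1^2-\frac{16}5vv_1&\text{in (III)}.
\end{cases}
\]
The formulas agree on the interfaces. So $\Theta$ is a locally Lipschitz function of $(v,v')\ne(0,0)$. It vanishes when $v'=0$ and tends to zero at the origin. We claim that almost everywhere
\begin{equation}\label{pt}
\cL-\Theta'\ge C^{-1}\cR-C\ep^2\cN,\qquad |\Theta|\le C\cR+v'^2 .
\end{equation}

In (I) we have $\Theta=v'P/v=vv'(r+\eta)$ and $|\gamma-\alpha(v)|\le C\ep(1+|\ell(v)|)$. So \eqref{pt} follows from \eqref{key}.

In (II) and (III) we have $|\Theta|\le CY^3\Omega^2\le C\cR$, and we may freeze the coefficients. Indeed,
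\[
Y^{-2}\le\ep,\qquad \Omega^\ep\le\ep Y^2,\qquad \big||v|^p-|v|\Omega^\ep\big|\le\ep\Omega^p,\qquad
\frac{|Y'|}{Y}+|l'|\le C\ep Y\frac{v_1+|v_2|}{\Omega}.
\]
Hence, with $l_*=l$ in (II) and $l_*=-\frac45$ in (III),
\[
\cL-\Theta'=Y^4\Big[3v_2^2+4l_*vv_2+l_*^2v^2-v_1\partial_v\vartheta-v_2\partial_{v_1}\vartheta\Big]+O(\ep)\cR .
\]
In (III) the bracket equals $3(v_2-v_1)^2+\frac15v_1^2+\frac{16}{25}v^2$. In (II) it equals
\[
3\Big(v_2-z+\frac{4l-3+\theta}{6}v\Big)^2+\theta z^2+(1+2l+\theta)vz
+\Big((1-l)^2-\theta-\frac{(4l-3+\theta)^2}{12}\Big)v^2 .
\]
Here $v,z\ge0$ and $1+2l+\theta>0$. For $\theta_0=0$, the last coefficient is $\frac14-\frac13l^2$ if $l\ge0$ and $\frac14(1+l)^2$ if $l<0$. Both are at least $\frac1{100}$. So for small $\theta_0$ the bracket is at least $C^{-1}(v_2^2+\Omega^2)$ in both regions, and \eqref{pt} follows.

Multiply \eqref{pt} by $\phi$ and integrate over each component of $\{(v,v')\ne(0,0)\}$. There are no boundary terms, and $\cL=0$ almost everywhere on the complement. The terms $\phi'\Theta$ and $2\phi'v'R$ are controlled by \eqref{pt} and \eqref{interp}. This proves \eqref{A}.

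Next, $R^2\le C\cR$ in all regions. Also
\[
g'(v)v'^2\le v'^2+C(\cR+v^2).
\]
For $v\le1$ this holds since $g'\le1$, and in (II) it holds since $\ell(v)\le Y^2$. In (I) with $v>1$, use $(v'/v)^2+\frac12\ell(v)\le r+\eta+\frac12$. Now \eqref{G} follows from \eqref{interp} and
\[
\int_I\phi\big(v''^2+g(v)^2\big)=\int_I\big(\phi R^2+2\phi g'(v)v'^2+2\phi'g(v)v'\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{limit}
Let $\ep_n\to0$, and let $v_n$ be defined on closed intervals $I_n\ni0$ of length at least $1$. Assume that on every bounded set $\int\cN$ is bounded and $\int\cR\to0$. Then a subsequence converges in $C^1_{loc}$, on the limiting interval, to $0$ or to a translate of $\g$.
\end{lemma}

\begin{proof}
The $H^2_{loc}$ bound gives a limit $V$, and $V\ge0$ because $v^-\le\ep|g(v)|$. On compact subsets of $\{V>0\}$ the function $v_n$ eventually lies in (I), so $r,\eta\to0$ in $L^2$ there. Thus $(\log V)''=-\frac12$ and $V''+V\log V=0$. So $V$ is a translate of $\g$ on each component of $\{V>0\}$. Since $\g$ has no zeros, such a component is the whole interval.
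\end{proof}

\subsection{Cells and their interaction terms}

\begin{definition}
A {\sl cell} for $v$ is a closed interval $I$ with endpoints $-\infty\le a<b\le\infty$ and length $d\ge1$ such that $v\in H^2(I)$ and the following holds. The set $\{v'=0,\ 1\le v\le2\}$ contains the finite endpoints, and it contains no point of $I$ at distance at least $1$ from both endpoints.
\end{definition}

On a cell we use the following notation. Terms that belong to an infinite endpoint are omitted.
\begin{gather*}
U=q_a+q_b,\qquad w=v-U,\qquad h=g(v)-g(U),\qquad \tau=q(d/2),\\
S=g(U)-g(q_a)-g(q_b)\ge0,\qquad \Sigma=(\varphi-\varphi(a))q_a'+(\varphi-\varphi(b))q_b'\le0,\\
\cE=\phi S+\sum_{i=a,b}\big(g'(U)-g'(q_i)\big)(\varphi-\varphi(i))q_i',\qquad \cI=\int_IS|\Sigma| .
\end{gather*}
Note that $R=w''+h+S$. We shall compare the two quantities
\[
\cK=\int_I\big(\cL_\phi+R(Z_a'+Z_b')\big),\qquad \cD=\cI+\int_I\phi\,(w''^2+h^2+w^2).
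\]
If $d=\infty$, then $S$, $\cE$, $\cI$ and $P(U)$ vanish.

\begin{lemma}\label{inter}
On a bounded cell,
\begin{equation}\label{I}
C^{-1}\tau^{9/4}\sup_I\phi\le\cI\le C\tau^{1/2}\inf_I\phi,\qquad \int_I\phi S^2\le C\cI .
\end{equation}
Moreover, as $\ep\to0$ and $d\to\infty$,
\begin{equation}\label{small}
\int_I\phi S^2=o(\cI),\qquad \int_I\phi P(U)\le o(\cI),\qquad \int_I|\cE w|=o(\cD).
\end{equation}
\end{lemma}

\begin{proof}
Two values of $\phi$ on $I$ differ at most by the factor $\Lambda=e^{\kappa d}$. By \eqref{q}, $(d\Lambda)^{10}\le C\tau^{-1/100}$. It suffices to work on the left half of $I$, where $q_b\le\tau\le q_a$. Write $\xi=x-a$ and $\mu=\mu(\xi)$. Since $S=\sum_iq_i(\ell(U)-\ell(q_i))$ and $g'=1+p\ell$,
\begin{equation}\label{S}
\tfrac12q_a^\ep q_b\le S\le Cq_a^{\ep+1/4}q_b^{3/4},\qquad
|\Sigma|\ge\Lambda^{-1}\xi\mu q_a\sup_I\phi,\qquad |\cE|\le C\Lambda d\,\mu(d)\,\phi S .
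\end{equation}
The upper bound for $\cI$ follows from $S\le C\tau^{3/4}$. For the lower bound, integrate over the interval of length $1/(4+4\mu(d))$ ending at the midpoint, where $q_a$ and $q_b$ are comparable to $\tau$.

If $\xi\le d/100$, then $S\le C\tau^{1.48}$ by \eqref{q}. The integral of $\phi S^2+\cE^2/\phi$ over this part is therefore at most $C\tau^{1/4}\cI$. If $\xi\ge d/100$, then $\mu\ge\mu(d)/100$ and $\Lambda^3q_a^{\ep/2}\le C$. So \eqref{S} and \eqref{mu} give
\[
\phi S^2\le\frac{C\Lambda q_a^\ep}{\xi\mu}S|\Sigma|\le \frac{C}{d\,\mu(d)}S|\Sigma|,\qquad
\frac{\cE^2}{\phi\mu^4}\le\frac{C\Lambda^3q_a^\ep\,\xi}{\mu^3}S|\Sigma|\le\frac{C}{\mu(d)^2}S|\Sigma| .
\]
Since $\mu(d)\to\infty$ in the limit considered, this proves both statements on $\phi S^2$. It also shows that $\int\cE^2\phi^{-1}(1+\mu^2)^{-2}=o(\cI)$.

Where $|w|\le q_a^{1/2}$, convexity and \eqref{mu} give $h/w\le g'(4q_a^{1/2})\le C-C^{-1}\mu^2$. Hence $(1+\mu^2)|w|\le C(|h|+|w|)$ there, and the Cauchy--Schwarz inequality applies. Where $|w|>q_a^{1/2}$, \eqref{S} gives $|\cE|\le C\Lambda d^2\tau^{1/2}\phi|w|$. So $\int|\cE w|=o(\cD)$.

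Finally,
\[
P(U)=2q_a'q_b'+2\int_0^{q_a}\!\!\int_0^{q_b}g'(s+s')\,ds\,ds'\le 2g'(U)q_aq_b .
\]
This is nonpositive for $\xi\ge K_0$, with $K_0$ an absolute constant. So the left half contributes at most $C\phi(a)q_b(a+K_0)$ to $\int\phi P(U)$. Integrating $S|\Sigma|$ over $K_0+1\le\xi\le K_0+2$ gives $\cI\ge C^{-1}\phi(a)q_b(a+K_0+1)$. The quotient of these two values of $q_b$ is at most $e^{-\mu(d-K_0-1)}$, which tends to zero.
\end{proof}

In particular, on every cell,
\begin{equation}\label{RD}
\int_I\phi\,(R^2+w'^2)\le C\cD .
\end{equation}

\subsection{The inequality on a cell}
We treat first the functions that are far from $U$, then those that are close to $U$, and then combine the two cases.

\begin{lemma}\label{far}
For every $\delta>0$ there are $C_\delta,\ep_\delta>0$ such that $\cK\ge C_\delta^{-1}\cD$ whenever $\ep<\ep_\delta$ and one of the following holds:
\begin{itemize}
\item[(i)] $d\le1/\delta$;
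\item[(ii)] within distance $3L$ of each finite endpoint there is a point of $I$ where $|w|\ge\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $N=\int_I\phi\cN$. At a finite endpoint $v\ge1$, so $\phi\le CN$ there. Hence $\cD\le CN$ by \eqref{I}, and $|\cK-\int_I\cL_\phi|\le C\ep N$ by \eqref{Z}. In view of \eqref{A}, it suffices to prove $N\le C_\delta\int_I\phi\cR$.

Suppose that $N>0$ and $\int_I\phi\cR=o(N)$ along a sequence with $\ep\to0$. Given $K$, there is $K'$ such that eventually $g(v)^2\ge Kv^2$ outside the set $A=\{1/K'\le v\le K'\}$. For a large fixed $K$, \eqref{G} then gives $N\le C\int_A\phi$. By Chebyshev's inequality there is $A'\subset A$ with $N\le C\int_{A'}\phi$ such that, uniformly for $x\in A'$,
\[
\int_Ie^{-|x-x'|}\cN\,dx'\le C,\qquad \int_Ie^{-|x-x'|}\cR\,dx'\to0 .
\]
By Lemma \ref{limit}, around any sequence of points of $A'$ the function $v$ converges to a translate of $\g$. Since $1<\g(0)<2$, the definition of a cell forces $A'$ to stay within bounded distance of the endpoints. Hence there is a finite endpoint, say $a$, with $N=O(\phi(a))$.

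On $I\cap[a,a+4L]$ the weight is comparable to $\phi(a)$. So $\int\cN$ is bounded and $\int\cR\to0$ on this set, and Lemma \ref{limit} applies around any points of $I\cap[a,a+3L]$. At an endpoint we have $v\ge1$ and $v'=0$, so the limit there is the Gausson centred at that endpoint. As $\g'$ has only one zero, $d\to\infty$. Far from the endpoints the limit is zero, again by the definition of a cell. So $w\to0$ uniformly on $I\cap[a,a+3L]$, and both (i) and (ii) fail.
\end{proof}

\begin{lemma}\label{near}
There is an absolute $\delta\in(0,\frac14)$ such that $\cK\ge C^{-1}\cD$ whenever $\ep$ is small, $I\ne\R$, $v'=0$ at the finite endpoints, $d\ge1/\delta$ and $\|w\|_{L^\infty(I)}\le2\delta$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\ep\to0$, $d\to\infty$, $\|w\|_\infty\to0$, $\cD>0$ and $\cK\le o(\cD)$.

\medskip\noindent\textbf{Step 1.} We expand $\cK$ around $U$. By the definition of $Z_a$,
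\[
\cL_\phi+R(Z_a'+Z_b')=R\big(\phi R+2(\phi w')'+2\gamma\phi w\big)-\gamma(\phi P+2R\Sigma).
\]
Put $B=h-g'(U)w\ge0$ and $B_G=G(v)-G(U)-g(U)w$. Then
\begin{align*}
\phi P+2R\Sigma={}&\phi P(U)+2S\Sigma+\phi(w'^2+2B_G)+2B\Sigma\\
&+2\cE w+2\big(\phi U'w+w'\Sigma-w\Sigma'\big)' .
\end{align*}
Here we used $q''=-g(q)$ and $q'''=-g'(q)q'$. At $a$, the quantities $\phi U'$, $\Sigma$ and $\Sigma'$ are $O(\phi(a)\Lambda d^3\tau^2)$, while $|w|+|w'|\le C(\cD/\phi(a))^{1/2}$. The same holds at $b$. By \eqref{I}, the boundary terms are $o(\cD)$. With \eqref{small} and \eqref{RD} we obtain
\begin{equation}\label{exp}
\cK\ge2\gamma\cI-o(\cD)+\int_I\cQ,
\end{equation}
where
\[
\cQ=\phi\big[(w''+h)(3w''+h+2\gamma w)-\gamma w'^2-2\gamma B_G\big]+2\gamma|\Sigma|B .
\]

\medskip\noindent\textbf{Step 2.} We estimate the tails. Let $J$ be the set of points of $I$ at distance at least $K$ from the endpoints, and put $m=-\ell(U+|w|)$. For $K$ large and far along the sequence, $m$ exceeds any prescribed constant on $J$, and $v>0$ on $\partial J$. We claim that
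\begin{equation}\label{tail}
\int_J\cQ\ge-4\sum_{\partial J}\phi m|ww'|-o(\cD)+C^{-1}\int_J\phi(w''^2+h^2+w^2).
\end{equation}
On $J$ we have $B_G\le0$, since $g'\le0$ between $U$ and $v$. Write $h=h_0+k$, where
\[
h_0=v\,\ell(|v|)-U\ell(U),\qquad k=2(v^-)^p/\ep .
\]
The quotient $h_0/w$ is the mean of $1+p\ell(|s|)$ between $U$ and $v$. On this segment $\log(|s|/(U+|w|))\le\ell(|s|)+m\le0$, and the left side has mean at least $-C$. Hence
\begin{equation}\label{dd}
h_0=-mw+O(|w|).
\end{equation}

We first dispose of $k$. For $x>a$ and $\mu=\mu(x-a)$, \eqref{mu} gives $\varphi(x)-\varphi(a)\ge\phi(x)(2\mu-2\kappa\mu^2)$. It follows that $\gamma|\Sigma|\ge\phi(U''-U)$. Also $-g(U)=U''-S\ge U''-CU$. At a point where $v=-s<0$ we have
\[
h_0=-g(s)-g(U),\qquad \ep B=s^p+pU^\ep s+\ep U^p,\qquad U\le|w| .
\]
If $s\le U$, then $B\ge k$ and $h_0\ge-g(U)$. If $s\ge U$, then $h_0\ge-2g(U)$. In both cases $0\le k\le h$ and
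\[
2\phi h_0k+2\gamma|\Sigma|B\ge\phi\,(4U''-C|w|)k .
\]
Since $k$ is a nonincreasing function of $v$, we have $\int_J\phi v''k\ge-\int_J\phi'v'k$. This is $o(\cD)$, because $|U'|\le\ep^{-1/2}|w|$ where $k\ne0$. As $w''+U''=v''$, we arrive at
\[
\int_J\cQ\ge-o(\cD)+\int_J\phi\Big[3w''^2-4mww''+h_0^2+k^2-\gamma w'^2-C|w|\big(|w|+|w''|+|h_0|+k\big)\Big].
\]

Next, $|q'|\le q\sqrt{1-\ell(q)}$ by \eqref{mu}, and $s\sqrt{1-\ell(s)}$ increases on $(0,1]$. Therefore
\[
|m'w|\le\frac{|U'|+|w'|}{U+|w|}\,|w|\le C\sqrt m\,|w|+|w'| .
\]
Integrate $-4\phi mww''$ by parts. The term containing $\phi'$ is $o(\cD)$ since $m\le1/\ep$. For large $m$ we have $4mw'^2+4m'ww'-\gamma w'^2\ge-Cw^2$. By \eqref{dd}, $|w|\le C|h_0|/m$, so the remaining errors are absorbed. This proves \eqref{tail}.

\medskip\noindent\textbf{Step 3.} We normalize near each finite endpoint, say $a$. The functions $(\phi(a)/\cD)^{1/2}w(a+\cdot)$ converge along a subsequence, weakly in $H^2_{loc}[0,\infty)$, to a function $W$. Put $V=1+\log\g=\frac32-\frac{x^2}4$. Locally uniformly, after the translation by $a$,
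\[
\frac hw\to V,\qquad \frac{2B_G}{w^2}\to V,\qquad \frac{B}{w^2}\to\frac1{2\g},\qquad \frac{|\Sigma|}{\phi(a)}\to\frac{x^2\g}{2},\qquad \frac{\phi}{\phi(a)}\to1 .
\]
So $W\in H^2(0,\infty)$ and $x^2W\in L^2$, whence $xW'^2+x^3W^2\in L^1$. Since $w'(a)=-q_b'(a)$, \eqref{I} gives $W'(0)=0$.

The limiting form of $\cQ/\cD$ is
\[
\cQ_0=(W''+VW)(3W''+VW+W)-\tfrac12W'^2-\tfrac12VW^2+\tfrac14x^2W^2 .
\]
Put $\rho_1=W''+VW$ and $\rho_2=-\g\,(W/\g)''$. The quadratic part of \eqref{key} at $\g$ is the identity
\[
\cQ_0=\rho_1^2-\rho_1\rho_2+\rho_2^2+\Big(-\frac32xW'^2+(1-x^2)WW'-\Big(\frac x4+\frac{x^3}8\Big)W^2\Big)',
\]
which can also be checked by expanding.

Divide \eqref{exp} by $\cD$. Use \eqref{tail} on $J$ and weak lower semicontinuity on $I\setminus J$. Then let $K\to\infty$ along a sequence on which the boundary terms tend to zero. We find $\rho_1=\rho_2=0$ at each finite endpoint. From $\rho_2=0$ we get $W=(A_0+A_1x)\g$. Then $\rho_1=A_0\g$ gives $A_0=0$, and $W'(0)=0$ gives $A_1=0$.

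Now fix $K$. Since $W=0$, the boundary terms in \eqref{tail} are $o(\cD)$, and
\[
\int_{I\setminus J}\phi(h^2+w^2)=o(\cD),\qquad \int_{I\setminus J}\cQ=o(\cD)+3\int_{I\setminus J}\phi w''^2 .
\]
So \eqref{exp} gives $\cK\ge(C^{-1}-o(1))\cD$, a contradiction.
\end{proof}

\begin{proposition}\label{cell}
If $\ep$ is small, then $\cK\ge C^{-1}\cD$ on every cell.
\end{proposition}

\begin{proof}
Take $\delta$ from Lemma \ref{near}. By the last two lemmas we may assume that $I\ne\R$, that $d>1/\delta$, and that $\{|w|\ge\delta\}$ is nonempty. Let $x_1$ and $x_2$ be the first and last points of this set. Call $a$ detached if $3L<x_1-a<\infty$, and call $b$ detached if $3L<b-x_2<\infty$.

Suppose that $a$ is detached. Choose a unit interval $T\subset[x_1-2L,x_1-L]$ which contributes at most $2\cD/L$ to $\int_I\phi(w''^2+h^2+w^2)$. Let $\chi$ be a smooth cutoff equal to $1$ to the left of $T$ and to $0$ to the right of $T$. Put
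\[
\tilde v=q_a+\chi(v-q_a)\ \text{ on }[a,\infty),\qquad \hat v=(1-\chi)v\ \text{ on }(-\infty,b].
\]
We claim that, as $\ep\to0$,
\[
\cK(v)=\cK(\tilde v)+\cK(\hat v)+o(\cD(v)),\qquad \cD(v)=\cD(\tilde v)+\cD(\hat v)+o(\cD(v)).
\]
Since $|w(x_1)|\ge\delta$, we have $\phi(x_1)\le C\cD$. So $\cI=o(\cD)$ by \eqref{I}. The interval $T$ lies at distance at least $L$ from $a$ and $b$, and $g$ is $C/\ep$-Lipschitz on bounded sets. Hence $T$ contributes at most $C\ep^{-2}(L^{-1}+e^{-L})\cD=o(\cD)$ to each of the six quantities. Outside $T$, recall that $\cL_\phi(q_a)=0$. So the integrands differ only through $q_a,Z_a$ to the right of $T$ and through $q_b,Z_b$ to the left of $T$. By \eqref{q}, \eqref{Z} and \eqref{RD}, these terms contribute $O(\ep^{-2}e^{-L})\cD$. This proves the claim.

If $b$ is detached, we make the corresponding cut to the right of $x_2$. Lemma \ref{near} applies to each outer piece. The remaining piece is defined on a cell and satisfies condition (ii) of Lemma \ref{far} with $\delta/2$. Adding the resulting inequalities finishes the proof.
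\end{proof}

\section{The monotonicity formula}

The endpoints of cells need not move continuously in time. We therefore attach the terms $\langle Z_a,v\rangle$ to modulation points, and show that the change is harmless.

\subsection{The corrector}
Fix an odd function $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $\langle\zeta,\g'\rangle=1$, and let $\omega=\sech$. Subscripts on $\zeta$ and $\omega$ denote translations. For a small absolute $\varrho>0$ put
\[
\cZ(v)=\big\{z\in\R:\ \langle\zeta_z,v\rangle=0,\ \ \|v-q_z\|_{L^2(z-1,z+1)}<\varrho\big\}.
\]
Whenever the second condition holds at $z$, we have $\int_{z-1}^{z+1}v^2\ge1$. Moreover, the function $z'\mapsto\langle\zeta_{z'},v\rangle$ then has derivative at least $\frac14$ for $|z'-z|\le r_0$, where $r_0\in(0,\frac12)$ is absolute. Hence $\cZ(v)$ is $r_0$-separated and has at most $C\|v\|_{L^2}^2$ points.

Let $\delta_0$ be an absolute constant, small compared with $\varrho^2$ and $r_0^2$. Let $\Gamma$ be smooth, with $\Gamma=1$ on $[0,\delta_0]$ and $\Gamma=0$ on $[2\delta_0,\infty)$. For $z\in\cZ(v)$ define
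\[
N_z=\int\omega_z(v-q_z)^2,\qquad T_z=H(q_z)+\langle Z_z,v-q_z\rangle,\qquad \cC_z=\Gamma(N_z)T_z .
\]
By \eqref{Z} and \eqref{Hq},
\begin{equation}\label{Cz}
|T_z|\le C\ep\phi(z)\qquad\text{if }N_z\le2\delta_0 .
\end{equation}
Along the flow $v_t=-R'$, the time derivatives of $z$, $N_z$ and $\cC_z$ are given by the following functions of $v$:
\begin{align*}
\dot z&=\langle\zeta_z',R\rangle/\langle\zeta_z',v\rangle,\\
\dot N_z&=\langle\omega_z',\,2vR-P-\dot zv^2\rangle-2\langle(\omega_zq_z)',\,R-\dot zv\rangle,\\
\dot\cC_z&=\Gamma(N_z)\big(\langle Z_z',R\rangle+\dot z\,\langle\partial_zZ_z,v-q_z\rangle\big)+\Gamma'(N_z)\dot N_zT_z .
\end{align*}
The last formula uses the second identity in \eqref{Hq}.

\begin{lemma}\label{static}
There is an absolute $\ep_0\in(0,1)$ such that the following holds for $\ep<\ep_0$. If $\phi$ is a slow weight and $v\in H^1(\R)$ satisfies $\int\phi v''^2<\infty$, then
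\[
\sum_{z\in\cZ(v)}\dot\cC_z+\int_\R\cL_\phi\ge C^{-1}\int_\R\phi R^2 .
\]
\end{lemma}

\begin{proof}
Truncating $v$ at infinity, we may assume that $v\in H^2(\R)$. Choose a maximal $1$-separated subset of $\{v'=0,\ 1\le v\le2\}$, and call its points anchors. They divide $\R$ into finitely many cells. Define $U,w,h$ cell by cell, and let $\cD_*$ be the sum of the quantities $\cD$. For an anchor $a$, let $X_a$ be the integral of $Z_a'R$ over the two adjacent cells. By Proposition \ref{cell} and \eqref{RD}, it suffices to prove
\begin{equation}\label{comp}
\Big|\sum_z\dot\cC_z-\sum_aX_a\Big|\le C\ep\cD_* .
\end{equation}

Let $\mathsf m$ be the measure $\phi(w''^2+h^2+w^2+R^2)\,dx$, with an additional atom $\cI$ at each endpoint of each bounded cell. Put
\[
D(z)=\frac1{\phi(z)}\int e^{-|x-z|/2}\,d\mathsf m(x).
\]
The sum of $\phi(z)D(z)$ over the anchors and the points of $\cZ(v)$ is at most $C\cD_*$. We have $\int\omega_zR^2\le CD(z)$ and $\int\omega_z(\cN+|P|)\le C(1+D(z))$. So \eqref{Z} and \eqref{Cz} give
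\begin{equation}\label{crude}
|\dot z|\le CD(z)^{1/2},\qquad |\dot\cC_z|\le C\ep\phi(z)(1+D(z)),\qquad |X_a|\le C\ep\phi(a)(1+D(a)).
\end{equation}

Call an anchor $a$ regular if $D(a)\le\delta_1$, where $\delta_1$ is a small absolute constant. For each adjacent cell, \eqref{I} gives $\tau^{9/4}\le CD(a)$. So these cells are long, and $N_a<\delta_0/2$. On an adjacent cell with other endpoint $b$ we have $q_aq_b\le\tau^2$, and beyond it $q_a\le\tau^2$. Hence
\begin{equation}\label{loc}
\int q_a^{3/4}e^{-|x-a|}|v-q_a|\le CD(a)^{1/2},\qquad
|X_a-\langle Z_a',R\rangle|\le C\ep\phi(a)D(a).
\end{equation}
In particular $|\langle\zeta_a,v\rangle|\le CD(a)^{1/2}$. So there is a point $z=z(a)\in\cZ(v)$ with $|z-a|\le CD(a)^{1/2}$ and $N_z<\delta_0$. From \eqref{Z}, \eqref{crude} and \eqref{loc} we get
\begin{equation}\label{fine}
|\dot\cC_{z(a)}-X_a|\le C\ep\phi(a)D(a).
\end{equation}

Conversely, let $z\in\cZ(v)$ satisfy $N_z\le2\delta_0$ and $D(z)\le\delta_2$, with $\delta_2$ small compared with $\delta_1$. Then $\int_{z-1}^{z+1}U^2\ge\frac12$. So there is an anchor $a$ with $|a-z|\le C$, and it is regular. Since $\|q_z-q_a\|_{L^2(z-1,z+1)}\le C\delta_0^{1/2}$, we have $|z-a|<r_0/2$. Hence $z=z(a)$.

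Thus every nonzero term of \eqref{comp} not covered by \eqref{fine} sits at a point where $D\ge\delta_2$. By \eqref{crude} it is at most $C\ep\phi D$ at that point. Summing gives \eqref{comp}.
\end{proof}

\subsection{Return to the original variables}
From now on $p_0=1+\ep_0$, $1<p<p_0$, and $u$ is an admissible solution. Let $\cT$ be the set of Lebesgue points of $u:(0,\infty)\to H^1$; its complement is a null set.

Given $\sigma>0$, choose $0<\nu\le\frac12\kappa\sqrt{\ep\sigma}$. In the variables \eqref{scale}, the function \eqref{wt} is then the primitive of a slow weight, and it does not depend on time. Define
\[
\cF_{\sigma,y}(t)=\ep^{\frac12}\sigma^{\frac12+\frac2\ep}\Big(H(v)-\sum_{z\in\cZ(v)}\cC_z\Big).
\]
The factor is chosen so that the first term equals $\int\varphi(\mathsf e+\lambda\sigma u^2)\,dx$.

\begin{proposition}\label{mono}
For $t_1<t_2$ in $\cT$,
\[
C^{-1}\int_{t_1}^{t_2}\!\!\int_\R\varphi_xR_\sigma^2\,dx\,dt\le\cF_{\sigma,y}(t_1)-\cF_{\sigma,y}(t_2).
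\]
The constant $C$ is absolute. Moreover, $\cF_{\sigma,y}(t)$ is bounded uniformly in $t$, in $y$, and in $\sigma$ in compact subsets of $(0,\infty)$.
\end{proposition}

\begin{proof}
By the implicit function theorem, the points of $\cZ(v(t))$ move along $C^1$ curves with bounded velocity $\dot z$. Such a curve can begin or end only where the distance in the definition of $\cZ$ equals $\varrho$, and $\Gamma(N_z)$ vanishes near such a point. By the equation and \eqref{mass}, $\sum\cC_z$ is therefore Lipschitz in time, with derivative $\sum\dot\cC_z$.

Now \eqref{flux} and Lemma \ref{static} give $\frac d{dt}\cF_{\sigma,y}\le-C^{-1}\int\varphi_xR_\sigma^2$ in distributions. This may be integrated between Lebesgue points. The bound on $\cF_{\sigma,y}$ follows from the $H^1$ bound and \eqref{Cz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Apply Proposition \ref{mono} with $\nu\le1$, and let $t_1\to0$ and $t_2\to\infty$.
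\end{proof}

\section{Soliton resolution}

Call a sequence $t_n\to\infty$ {\sl solitonic} if it has the following property. Whenever $x_n/t_n\to c\in(0,\infty)$ and $u(t_n,x_n+\cdot)\rightharpoonup V$ in $H^1$ along a subsequence, we have
\[
V''+|V|^p=cV .
\]
In that case $V=(c-\partial_x^2)^{-1}|V|^p\ge0$, so $V$ is zero or a translate of $Q_c$.

\begin{lemma}\label{profile}
Let $t_n$ be solitonic. Along a subsequence there are speeds $c_j>0$ with $\sum M(Q_{c_j})\le M(u_0)$, and points $x_{j,n}$ with $x_{j,n}/t_n\to c_j$ and $|x_{i,n}-x_{j,n}|\to\infty$ for $i\ne j$, such that for every $\beta>0$ different from all $c_j$,
\[
w_n:=u(t_n)-\sum_{c_j>\beta}Q_{c_j}(\cdot-x_{j,n})\to0\quad\text{in }L^\infty(x>\beta t_n).
\]
Moreover, if $\sigma>\beta$ and $y_n=o(t_n)$, then
\begin{equation}\label{split}
\cF_{\sigma,y_n}(t_n)=-\lambda\Phi(\sigma)+o(1)+\int\varphi\big((\partial_xw_n)^2+\lambda\sigma w_n^2\big),
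\end{equation}
where $\Phi(\sigma)=\sum_jM(Q_{c_j})(c_j-\sigma)^+$.
\end{lemma}

\begin{proof}
Fix $\beta$. As long as the remainder does not tend to zero in $L^\infty(x>\beta t_n)$, we can extract a nonzero weak limit around new points, whose distance from the previous ones diverges. By Lemma \ref{exist} these points are $O(t_n)$. So the limit is a soliton of speed at least $\beta$. The masses of these limits sum to at most $M(u_0)$, so the process stops. A diagonal argument as $\beta\to0$ gives the first assertion.

The remainder $w_n$ tends weakly to zero around each $x_{j,n}$ with $c_j>\beta$, and $\int\varphi|w_n|^{p+1}\to0$. Hence $\int\varphi(\mathsf e+\lambda\sigma u^2)$ equals the integral in \eqref{split} plus the contributions of the individual solitons, up to $o(1)$.

Passing to a subsequence, we may assume that the distance from each $x_{j,n}$ to $\sigma t_n+y_n$ either diverges or stays bounded. In the first case the soliton contributes $-\lambda M(Q_{c_j})(c_j-\sigma)^++o(1)$, by \eqref{sol}. In the second case $c_j=\sigma$, and $v-q_a\to0$ locally, where $a$ is the rescaled position of the soliton. There is then exactly one nearby $z\in\cZ(v)$ with $N_z\le2\delta_0$. It satisfies $z-a\to0$ and $\cC_z=H(q_a)+o(1)$, so it cancels the contribution of this soliton. All other correctors tend to zero by \eqref{Cz}.
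\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{Step 1.} We find times at which $u$ is resolved. Let $j\ge1$. Integrate Proposition \ref{mono}, with $y=0$ and a fixed $\nu$, over $1/(2j)\le\sigma\le2j$. Since $R_{x/t}^2\le2R_\sigma^2+2t^{-2}u^2$ for $|\sigma-x/t|\le1/t$, we obtain
\[
\int_1^\infty\rho_j(t)\,\frac{dt}t<\infty,\qquad \rho_j(t):=\int_{t/j}^{jt}\Big|u_{xx}+|u|^p-\frac xtu\Big|^2dx .
\]
Choose $\theta_j>0$ so that $\rho=\sum\theta_j\rho_j$ is still integrable with respect to $dt/t$. Call a sequence $s_n\to\infty$ in $\cT$ good if $\rho(s_n)\to0$. For every $t_n\to\infty$ there are good sequences $s_n^\pm$ with
\begin{equation}\label{near-times}
s_n^-\le t_n-1,\qquad s_n^+\ge t_n+1,\qquad s_n^\pm/t_n\to1 .
\end{equation}
Indeed, take $\delta_n\to0$ with $\delta_nt_n\ge1$ and $\int_{t_n/2}^\infty\rho\,dt/t\le\delta_n^2$. Then choose $s_n^\pm$ between $(1\pm\delta_n)t_n$ and $(1\pm2\delta_n)t_n$ with $\rho(s_n^\pm)\le C\delta_n$.

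A good sequence is solitonic, so Lemma \ref{profile} applies to it. Let $0<\beta'<\beta$ be such that $[\beta',\beta]$ contains no $c_j$, and let $K>\sigma_*$. Subtract the equations of the solitons from $R_{x/s_n}$. Since $w_n$ is bounded in $L^2$ and tends to zero uniformly on $x>\beta's_n$, we find
\[
\partial_x^2w_n-\frac{x}{s_n}w_n\to0\quad\text{in }L^2(\beta's_n,Ks_n).
\]
Multiply by $\chi(x/s_n)w_n$, with $0\le\chi\in C_c^\infty(\beta',K)$, and use Lemma \ref{exist} for $x>\sigma_*s_n$. This gives $w_n\to0$ in $H^1(x>\beta s_n)$. By \eqref{split} and monotonicity, for all $\sigma>0$ and $y\in\R$,
\begin{equation}\label{lim}
\lim_{t\to\infty,\ t\in\cT}\cF_{\sigma,y}(t)=-\lambda\Phi(\sigma).
\end{equation}
So $\Phi$ is the same for all good sequences. Since $\Phi''=\sum_jM(Q_{c_j})\delta_{c_j}$, the speeds $c_j$ and their multiplicities are also the same. We fix them from now on.

\medskip\noindent\textbf{Step 2.} We show that every sequence $t_n\to\infty$ is solitonic. Let $x_n/t_n\to c>0$ and $u(t_n,x_n+\cdot)\rightharpoonup V$. Put $y_n=x_n-ct_n=o(t_n)$, and take $s_n^\pm$ as in \eqref{near-times}. By Step 1 and \eqref{split}, both $\cF_{c,y_n}(s_n^-)$ and $\cF_{c,y_n}(s_n^+)$ tend to $-\lambda\Phi(c)$. Proposition \ref{mono} gives
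\[
\int_{t_n-1}^{t_n+1}\!\!\int_\R\sech\big(\nu(x-ct-y_n)\big)R_c^2\,dx\,dt\to0 .
\]
Since $u_t+cu_x=-\partial_xR_c$, the functions $u(t_n+s,x_n+cs+\cdot)$ converge to $V$ in distributions for every $|s|\le1$. They are bounded in $H^1$, so they converge locally uniformly. Passing to the limit in $R_c$ gives $V''+|V|^p=cV$.

\medskip\noindent\textbf{Step 3.} We identify the decomposition along an arbitrary sequence $t_n\to\infty$ in $\cT$. Lemma \ref{profile} gives speeds $\tilde c_j$, a function $\tilde\Phi$ and remainders $w_n$. Let $0\le\chi\in C_c^\infty(0,\infty)$. By \eqref{mass}, $|\frac d{dt}\int\chi(x/t)u^2|\le C/t$. Comparing the times $t_n$ and $s_n^+$, we get
\[
\sum_j\chi(\tilde c_j)M(Q_{\tilde c_j})\le\lim_{n\to\infty}\int\chi(x/t_n)u(t_n)^2\,dx=\sum_j\chi(c_j)M(Q_{c_j}).
\]
Hence $\tilde\Phi\le\Phi$. On the other hand, \eqref{split} and \eqref{lim} with $y=0$ give
\[
0\le\lim_{n\to\infty}\int\varphi\big((\partial_xw_n)^2+\lambda\sigma w_n^2\big)\,dx=\lambda\big(\tilde\Phi(\sigma)-\Phi(\sigma)\big).
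\]
So $\tilde\Phi=\Phi$, the two families of speeds coincide, and $w_n\to0$ in $H^1(x>\sigma t_n)$. Given $\beta$, we apply this with $\sigma=\beta$ and with $\beta'$ in place of $\beta$ in Lemma \ref{profile}. It follows that
\[
\Delta(t):=\inf_{(x_j)}\Big\{\Big\|u(t)-\sum_{c_j>\beta}Q_{c_j}(\cdot-x_j)\Big\|_{H^1(x>\beta t)}
+\sum_{c_j>\beta}\Big|\frac{x_j}t-c_j\Big|+\sum_{\substack{i\ne j\\ c_i,c_j>\beta}}\frac1{|x_i-x_j|}\Big\}
\]
tends to zero as $t\to\infty$ in $\cT$. Finally, $\Delta$ is lower semicontinuous, because $u$ is weakly continuous in $H^1$. Since $\cT$ is dense, $\Delta(t)\to0$ as $t\to\infty$ without restriction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The mass inequality is contained in Lemma \ref{profile}. Fix $t_0\in\cT$ and $\sigma>0$. As $y\to-\infty$, we have $\cF_{\sigma,y}(t_0)\to2E(u(t_0))+\lambda\sigma M(u_0)$, by \eqref{Cz}. Proposition \ref{mono} and \eqref{lim} therefore give
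\[
-\lambda\Phi(\sigma)\le2E(u_0)+\lambda\sigma M(u_0).
\]
Letting $\sigma\to0$ and using \eqref{sol}, we obtain $\sum_jE(Q_{c_j})\le E(u_0)$. If $E(u_0)<0$, this sum is not empty, and
\[
2|E(u_0)|\le\lambda\sum_jc_jM(Q_{c_j})\le\lambda c_1M(u_0).\qedhere
\]
\end{proof}

\end{document}
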